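\documentclass[11pt]{article}
\usepackage{fullpage,times}
\usepackage{amsmath,amssymb}

\newcommand{\dist}{\mathbf{dist}}
\newcommand{\eps}{\epsilon}
\newcommand{\Near}{\mathbf{Near}}
\newcommand{\Blur}{\mathbf{Blur}}
\newcommand{\tO}{\tilde{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}
\def\Proof{\par\noindent{\bf Proof:~}}
\def\Proofof#1{\par\medskip\noindent{\bf Proof of #1:~}}
\def\QED{\quad\rule{4pt}{8pt}\par\medskip}
\renewcommand{\paragraph}[1]{\par\medskip\noindent\textbf{#1}}

\begin{document}

\title{Partially Dynamic Probabilistic Tree Embeddings with $O(\log n)$ stretch}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We maintain a probabilistic tree embedding of a weighted graph with the optimal expected stretch $O(\log n)$ in $m^{1+o(1)}$ total time, under edge deletions or under edge insertions. The earlier decremental algorithm has stretch $O(\log^3 n)$.
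Our construction also lowers the stretch of fully dynamic embeddings with $m^{1/k+o(1)}$ update time from $O(\log^{3k-2}n)$ to $O(\log^k n)$, and it computes a static embedding of stretch $O(\log n)$ with near-linear work and polylogarithmic depth.
\end{abstract}

\section{Introduction}

Many optimization problems on a network become easy once its distances are replaced by those of a random tree. For a fixed network the price of this replacement is known to be $\Theta(\log n)$. We ask whether the same price can be kept, at small cost per update, while the edges of the network change.

\paragraph{Dynamic tree embeddings:}
Let $G=(V,E)$ be an undirected graph with $n\ge 2$ nodes and integer weights in $[1,W]$, where $W=n^{O(1)}$. Let $m\ge n$ bound the number of edges at any time. A \emph{tree embedding} with \emph{stretch} $\alpha$ is a random tree $T$ with nonnegative edge lengths, whose nodes include $V$, such that for all $u,v\in V$
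\[
\dist(u,v,T)\ge \min\{\dist(u,v),\,nW\}\ \text{ always},\qquad
\mathbb{E}[\dist(u,v,T)]\le \alpha\cdot\dist(u,v).
\]
Here $\dist(u,v)$ is the distance in $G$. The cap $nW$ affects only disconnected pairs.

A dynamic algorithm stores $T$ explicitly and has to meet both conditions after every update. It is \emph{decremental} if the updates are edge deletions, \emph{incremental} if they are edge insertions, and \emph{partially dynamic} in either case. A \emph{fully dynamic} algorithm accepts any mixture of the two. As in earlier work on the problem, the update sequence is oblivious, that is, independent of the coins of the algorithm. We recall the main known bounds.

\paragraph{Static embeddings:}
Following Alon, Karp, Peleg and West \cite{AKPW95}, Bartal \cite{Bar96} obtained stretch $O(\log^2 n)$ and showed that some graphs require $\Omega(\log n)$. He later improved the upper bound to $O(\log n\log\log n)$ \cite{Bar98}. Fakcharoenphol, Rao and Talwar \cite{FRT04} reached $O(\log n)$, using the random partitions of C\u{a}linescu, Karloff and Rabani \cite{CKR04}. Blelloch, Gu and Sun \cite{BGS17} sample such a tree in $O(m\log n)$ time.

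\paragraph{Parallel embeddings:}
With polylogarithmic depth, stretch $O(\log n)$ was obtained with $\tO(n^2)$ work for an explicitly given metric \cite{BGT12}, and with $\tO(m^{1+\delta})$ work for a graph, for any constant $\delta>0$ \cite{FL18}. Becker, Emek and Lenzen \cite{BEL20} build an embedding from polylogarithmically many approximate single-source shortest path (SSSP) computations. They follow \cite{Bar96} and do not reach the optimal stretch.

\paragraph{Decremental embeddings:}
Forster, Goranci and Henzinger \cite{FGH21} maintain stretch $O(\log^3 n)$ in $m^{1+o(1)}$ total time. Their partitions lose $O(\log^2 n)$ at each distance scale, and the losses of the scales add up. This left open whether the static bound can be attained in almost linear total time.

\paragraph{Fully dynamic embeddings:}
For every constant $k\ge2$, the same paper obtains stretch $O(\log^{3k-2}n)$ with $m^{1/k+o(1)}$ amortized update time. Letting $k$ grow makes both quantities $n^{o(1)}$.

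\subsection{Our contributions}

We settle the partially dynamic problem. In the next theorem the stretch is optimal up to a constant, and the total time is optimal up to a factor $m^{o(1)}$.

\begin{theorem}\label{thm:main}
A tree embedding with stretch $O(\log n)$ can be maintained in $m^{1+o(1)}$ total time, both in the decremental and in the incremental setting. The tree has depth $O(\log n)$ and leaf set $V$. Over the whole update sequence, the path from any given leaf to the root changes $O(\log^3 n)$ times. The bounds on time and on changes hold for every outcome of the coins.
\end{theorem}

The algorithm sees the graph only through $O(\log^5 n)$ instances of approximate SSSP. This fact and the small number of changes give two further results.

\begin{theorem}\label{thm:parallel}
A tree embedding with stretch $O(\log n)$ of a static graph can be sampled on a PRAM with $\tO(m)$ work and polylogarithmic depth.
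\end{theorem}

\begin{theorem}\label{thm:full}
For every constant integer $k\ge1$, a fully dynamic tree embedding with stretch $O(\log^k n)$ can be maintained with $m^{1+o(1)}$ preprocessing time and $m^{1/k+o(1)}$ amortized update time.
\end{theorem}

We do not know whether the tradeoff in Theorem~\ref{thm:full} is optimal.

Our use of samples resembles an idea in the decremental distance oracle of Abraham and Chechik \cite{AC13}. They use approximate distances from a random sample as a test. Whatever the sample serves is left to it, and what fails the test is \emph{light} and can be handled by a more accurate method. Since the test is approximate, it is given a margin, so that its errors do not harm the accurate method. We chain $O(\log^2 n)$ such tests, with each sample acting as the test for the later ones.

Several ingredients are borrowed. The random radius and the telescoping of ball sizes come from \cite{CKR04,FRT04}. Samples of geometrically growing density go back to \cite{Bou85,TZ05}, and giving rarer centers larger radii resembles the random shifts of \cite{MPX13}. Lemma~\ref{lem:blur} is the blurry ball growing of \cite{BEL20}, which we run dynamically. Theorem~\ref{thm:full} follows from Theorem~\ref{thm:main} by the reduction of \cite{FGH21}. The new part is the partition of Section~\ref{sec:main}, which achieves the local separation bound of \cite{FRT04} from a few approximate balls around \emph{sets} of nodes (Lemma~\ref{lem:separate}).

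\paragraph{Additional related work:}
Our trees are not subgraphs of $G$. Dynamic spanning trees with average stretch $n^{o(1)}$ are studied in \cite{FG19,CZ20}, and a recent preprint \cite{Haj26} gives static spanning trees with expected stretch $O(\log n)$. Decremental embeddings into $\ell_p$ are studied in \cite{BHKOS24}.

\section{Preliminaries}

For $S\subseteq V$ let $B(S,r)=\{v\mid \dist(v,S)\le r\}$, with $B(\emptyset,r)=\emptyset$. A set \emph{separates} $u$ and $v$ if it contains exactly one of them. A set that changes over time is \emph{monotone} if it never gains nodes (in the decremental setting) or never loses nodes (in the incremental setting). We fix
\[
\ell=\lceil\log_2(nW)\rceil+10,\qquad L=64\ell^2,\qquad \eps=\frac1{24L}.
\]
Thus $11\le \ell=O(\log n)$ and $\eps\le 1/\ell^2$. Every probability below refers to one arbitrary fixed moment of the update sequence. The graph at that moment does not depend on our coins.

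\subsection{Existing approximate SSSP algorithms}

We use the following results as black boxes.

\begin{theorem}\label{thm:sssp}
Let $G$ be an undirected graph with polynomially bounded positive integer weights, let $s$ be a source, and let $\eta\ge 1/\log^{O(1)}n$. There are deterministic algorithms that give explicit estimates $\delta(v)$ with $\dist(s,v)\le\delta(v)\le(1+\eta)\dist(s,v)$ for all nodes $v$:\\
(1) under edge deletions, in $m^{1+o(1)}$ total time \cite{BPS21};\\
(2) under edge insertions, in $m^{1+o(1)}$ total time \cite{Liu25};\\
(3) for a static graph, with $\tO(m)$ work and polylogarithmic depth \cite{RGHZL22}.
\end{theorem}

We need them in two derived forms. Proofs that do not follow their statements are in Appendix~\ref{sec:missing}.

\begin{lemma}\label{lem:near}
Given a monotone set $S$ and a fixed $r>0$, one can deterministically maintain a monotone set $\Near(S,r)$ with
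$B(S,r)\subseteq\Near(S,r)\subseteq B(S,(1+\eps)r)$,
using at most one SSSP instance and $m^{1+o(1)}$ total time.
\end{lemma}

Even for random $r$, the set $\Near(S,r)$ may separate the ends of a very short edge with probability about $\eps$. Growing it a few more times, by smaller and smaller random radii, removes this defect.

\begin{lemma}\label{lem:blur}
Let $S$ be a fixed set, let $0<\sigma\le 2^\ell$, and let $0<r\le 12L\sigma$. Using at most $\ell+1$ SSSP instances and $m^{1+o(1)}$ total time, one can maintain a random monotone set $\Blur(S,r,\sigma)$ such that:\\
(1) $B(S,r)\subseteq\Blur(S,r,\sigma)\subseteq B(S,r+\sigma)$ always;\\
(2) it separates any given $u$ and $v$ with probability at most $C\,\dist(u,v)/\sigma$, where $C=12e^6$.
\end{lemma}

\section{Stretch $O(\log n)$ with $m^{1+o(1)}$ total update time}\label{sec:main}

This section proves Theorem~\ref{thm:main}. The decremental and incremental algorithms differ only inside Lemma~\ref{lem:near}, so we treat them together.

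At distance scale $\Delta$, the static algorithm of \cite{FRT04} draws a radius $r=\Theta(\Delta)$ and a random order of the nodes. It assigns each node to the first node in the order that lies within distance $r$. A dynamic search from every center is too expensive. One could prune each search at the nodes that earlier centers serve. But such a search must take in new nodes when deletions move them away from their old centers, and so it is no longer decremental.

Instead we search from a whole random sample at once. This tells a node $v$ that some sampled center is close, but not which one. If only one center is close, its name can be read bit by bit, by searching from the centers whose names have a given bit. We therefore try the samples in order of slowly increasing density. If the earlier samples did not serve $v$, then $v$ is likely to be light for the current one, in the sense that its ball is expected to hold only $O(1/\log n)$ sampled nodes. For this inference to be valid, the current ball with all its approximation errors has to fit inside the balls already tested. We ensure this by shrinking the radius slightly from each sample to the next.

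Lightness also controls the stretch. Each of the $O(\log n)$ searches for the bits might separate two nearby nodes, which would cost an extra logarithmic factor. However, these searches influence the outcome only if two centers are close, and for a light node this is rarer by the same factor.

\paragraph{The algorithm:}
Let $h=\lceil\log_2(nW)\rceil$. The data structure has five components. The first four are built separately for every scale $\Delta=2^i$ with $0\le i<h$. Fix a scale and put $\sigma=\Delta/(32L)$. Give the nodes distinct $\ell$-bit names.

\medskip
\textbf{The first component} consists of samples $S_1,\dots,S_L$ and radii $r_1,\dots,r_L$, all drawn once at the start. Divide the indices $1,\dots,L$ into $2\ell$ consecutive \emph{blocks} of length $32\ell$, numbered $z=0,\dots,2\ell-1$. For $t$ in block $z$, the sample $S_t$ contains each node independently with probability $p_t=2^{z-2\ell}$. In particular $p_L=1/2$. Independently, draw $J$ uniformly from $\{2L+1,\dots,3L\}$ and set
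\[
r_t=4(J-t)\sigma .
\]
Note that $r_t>0$ and $r_t+\sigma\le 12L\sigma<\Delta/2$.

The next lemma makes lightness precise. We will apply it to shrinking balls around a node.

\begin{lemma}\label{lem:light}
Let $O_1\supseteq\dots\supseteq O_L$ be fixed nonempty sets of nodes, and let $\lambda_t=p_t|O_t|$. For $s<L$, let $U_s$ be the event that $S_s\cap O_s$ is a single node and that this node lies in $O_{s+1}$. Then for every $t\le L$,
\[
\Pr[\text{none of }U_1,\dots,U_{t-1}\text{ occurs}]\le 2\exp\bigl(-8\ell\min\{\lambda_t,1/2\}\bigr).
\]
\end{lemma}

\textbf{The second component} tests whether a sample is close. For every $t$ it maintains
\[
X_t=\Blur(S_t,r_t,\sigma).
\]

\textbf{The third component} reads names. For $1\le a\le\ell$ and $b\in\{0,1\}$, let $S_{t,a,b}$ be the set of nodes of $S_t$ whose $a$-th bit is $b$. The component maintains
\[
Y_{t,a,b}=\Blur(S_{t,a,b},\,r_t+\sigma,\,\sigma).
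\]
All calls to $\Blur$ use independent coins.

\begin{claim}\label{clm:instances}
Over all scales, the second and third components use $O(\log^5 n)$ SSSP instances and $m^{1+o(1)}$ total time.
\end{claim}
\Proof
There are $hL(2\ell+1)$ sets, and Lemma~\ref{lem:blur} applies to each.
\QED

\textbf{The fourth component} assigns a center to every node.

\begin{definition}[captures]
The sample $S_t$ \emph{captures} $v$ if $v\in X_t$ and there is no $a$ with $v\in Y_{t,a,0}\cap Y_{t,a,1}$.
\end{definition}

\begin{claim}\label{clm:capture}
(1) If $S_t$ captures $v$, then $S_t\cap B(v,r_t+\sigma)$ is a single node, and its $a$-th bit is the unique $b$ with $v\in Y_{t,a,b}$. We say that $S_t$ \emph{offers} this node to $v$.\\
(2) If $S_t\cap B(v,r_t+2\sigma)=\{c\}$ and $\dist(v,c)\le r_t$, then $S_t$ captures $v$ and offers $c$.
\end{claim}
\Proof
(1) Since $v\in X_t$, some $c\in S_t$ is within $r_t+\sigma$ of $v$. If the $a$-th bit of such a node is $b$, then $v\in Y_{t,a,b}$, and hence $v\notin Y_{t,a,1-b}$. This determines every bit of $c$.

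(2) We have $v\in B(S_t,r_t)\subseteq X_t$. If the $a$-th bit of $c$ is $b$, then no node of $S_{t,a,1-b}$ is within $r_t+2\sigma$ of $v$, so $v\notin Y_{t,a,1-b}$.
\QED

The \emph{center} $c(v)$ is the node offered by the first sample that captures $v$. If no sample captures $v$, we set $c(v)=v$. In both cases $\dist(v,c(v))<\Delta/2$. We write $c_i(v)$ for the center at scale $2^i$. Since weights are at least $1$, we have $c_0(v)=v$.

\begin{claim}\label{clm:changes}
Each $c_i(v)$ changes at most $2L$ times. Maintaining all centers takes $\tO(n)$ additional total time.
\end{claim}

\textbf{The fifth component} is the tree $T$. For $0\le i\le h$, its nodes at level $i$ are the distinct sequences $(c_{h-1}(v),\dots,c_i(v))$ over $v\in V$. The root is the empty sequence, at level $h$. The parent of a node at level $i<h$ is obtained by dropping its last entry, and the edge between them has length $2^i$. We identify $v$ with its sequence at level $0$.

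\begin{claim}\label{clm:tree}
The path from a leaf to the root changes $O(\log^3 n)$ times. Maintaining $T$ takes $\tO(n)$ additional total time.
\end{claim}
\Proof
The path of $v$ is determined by the centers of $v$, so it changes at most $2Lh$ times. Store $T$ as a trie, with the children of each node in a balanced search tree. Each change inserts one sequence of length $h$ and deletes another.
\QED

\paragraph{The query algorithm:}
Given distinct $u$ and $v$, find the level $i$ of their lowest common ancestor by comparing their centers, and return $\dist(u,v,T)=2(2^i-1)$. This takes $O(\log n)$ time.

\medskip
It remains to bound the stretch. The main step concerns a single scale.

\begin{lemma}\label{lem:separate}
Let $u\neq v$ and $d=\dist(u,v)\le\Delta/16$. At scale $\Delta$,
\[
\Pr[c(u)\ne c(v)]\le O\!\left(\frac d\Delta\right)\ln\frac{|B(u,\Delta/2)|}{|B(u,\Delta/16)|}+2^{-2\ell}.
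\]
\end{lemma}
\Proof
Let $k=\lceil d/\sigma\rceil$, so $1\le k\le 2L$. Condition on $J$ for now, and define inner and outer balls
\[
I_t=B(u,r_t-k\sigma),\qquad O_t=B(u,r_t+(k+2)\sigma).
\]
Both contain $u$. A node of $I_t$ is within $r_t$ of both $u$ and $v$. A node outside $O_t$ is farther than $r_t+2\sigma$ from both. Let $\lambda_t$ and $U_t$ be as in Lemma~\ref{lem:light}.

Say that $S_t$ \emph{splits} the pair if it captures exactly one of $u,v$, or captures both and offers them different nodes. By Claim~\ref{clm:capture}(1), this requires that $X_t$ or some $Y_{t,a,b}$ separates $u$ and $v$. We need two sharper observations.

(a) \emph{If $S_t$ misses $O_t\setminus I_t$, it does not split the pair.} Consider $X_t$ or any $Y_{t,a,b}$. The set it is grown from either meets $I_t$ or misses $O_t$. In the first case it contains both $u$ and $v$, and in the second case it contains neither.

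(b) \emph{If $|S_t\cap O_t|=1$, then $S_t$ splits the pair only if $X_t$ separates it.} Indeed, neither node can lie in both $Y_{t,a,0}$ and $Y_{t,a,1}$. So each is captured exactly when it lies in $X_t$, and it is then offered the only node of $S_t\cap O_t$.

Define a bad event $A_t$ and a factor $\phi$ as follows. If $k=1$, then $A_t$ is the event that $S_t$ splits the pair, and $\phi=Cd/\sigma$. If $k\ge2$, then $A_t$ is the event that $S_t$ meets $O_t\setminus I_t$, and $\phi=1$. In both cases a split implies $A_t$, and $k\phi\le Cd/\sigma$. Moreover,
\begin{equation}\label{eq:bad}
\Pr[A_t]\le \phi\cdot p_t|O_t\setminus I_t|\cdot(1+2\ell\lambda_t).
\end{equation}
For $k\ge2$ this is a union bound. For $k=1$, the sample meets $O_t\setminus I_t$ with probability at most $p_t|O_t\setminus I_t|$. It does so and has a second node in $O_t$ with probability at most $p_t|O_t\setminus I_t|\lambda_t$. Given $S_t$, each blurred set separates the pair with probability at most $\phi$, by Lemma~\ref{lem:blur}. By (a) and (b), we need to count $X_t$ only on the first of these two events, and the $2\ell$ sets $Y_{t,a,b}$ only on the second. This proves \eqref{eq:bad}.

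Suppose that $U_s$ occurs and $A_s$ does not. Then the only node of $S_s\cap O_s$ lies in $I_s$. For $k\ge2$ this follows from the definition of $A_s$. For $k=1$ it follows from the shrinking of the radii, which gives $O_{s+1}=I_s$. By Claim~\ref{clm:capture}(2), $S_s$ captures both $u$ and $v$.

Now let $s$ be the first index for which $U_s$ occurs, if there is one. If none of $A_1,\dots,A_s$ occurs, then $S_s$ captures both nodes and none of $S_1,\dots,S_s$ splits them, so $c(u)=c(v)$. Given $J$, the event $A_t$ depends only on $S_t$ and on the coins of its blurred sets. It is therefore independent of $U_1,\dots,U_{t-1}$. Writing $R_t$ for the probability that none of $U_1,\dots,U_{t-1}$ occurs, we get
\[
\Pr[c(u)\ne c(v)\mid J]\le R_L+\sum_{t=1}^L R_t\Pr[A_t].
\]
Apply Lemma~\ref{lem:light}, noting that $\lambda_L\ge1/2$. The term $R_L$ and the terms with $\lambda_t\ge1/2$ add up to at most $2(L+1)e^{-4\ell}\le2^{-2\ell}$. For the other terms use \eqref{eq:bad}, the inequality $(1+2x)e^{-8x}\le e^{-x}$ for $x\ge0$, and
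\[
p_t|O_t\setminus I_t|=\lambda_t\left(1-\frac{|I_t|}{|O_t|}\right)\le\lambda_t\ln\frac{|O_t|}{|I_t|}.
\]
This gives
\[
\Pr[c(u)\ne c(v)\mid J]\le 2^{-2\ell}+2\phi\sum_{t=1}^L\lambda_te^{-\ell\lambda_t}\ln\frac{|O_t|}{|I_t|}.
\]

We now average over $J$. The balls $I_t$ and $O_t$ depend only on $j=J-t$, and $L<j<3L$. Their sizes are $N_j^-=|B(u,(4j-k)\sigma)|$ and $N_j^+=|B(u,(4j+k+2)\sigma)|$. Each pair $(j,t)$ arises from at most one of the $L$ values of $J$, so
\[
\Pr[c(u)\ne c(v)]\le2^{-2\ell}+\frac{2\phi}{L}\sum_{L<j<3L}\ln\frac{N_j^+}{N_j^-}\ \sum_{t=1}^L p_tN_j^+e^{-\ell p_tN_j^+}.
\]
Put $x_z=\ell\,2^{z-2\ell}N_j^+$. The inner sum equals $32\sum_z x_ze^{-x_z}$. We have $xe^{-x}\le2\int_{x/2}^xe^{-y}dy$, and the intervals $(x_z/2,x_z]$ are disjoint. Hence the inner sum is at most $64$.

The intervals $[4j-k,4j+k+2]$ lie inside $[2L,16L]$. Each unit interval with integer endpoints is contained in at most $\lceil(2k+2)/4\rceil\le k$ of them. Since $2L\sigma=\Delta/16$ and $16L\sigma=\Delta/2$, telescoping gives
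\[
\sum_{L<j<3L}\ln\frac{N_j^+}{N_j^-}\le k\ln\frac{|B(u,\Delta/2)|}{|B(u,\Delta/16)|}.
\]
The lemma follows because $k\phi/L\le Cd/(\sigma L)=32Cd/\Delta$.
\QED

\begin{lemma}\label{lem:stretch}
The tree $T$ is a tree embedding with stretch $O(\log n)$.
\end{lemma}
\Proof
Let $u\ne v$, let $d=\dist(u,v)$, and let $i\ge1$ be the level of their lowest common ancestor. Then $2^i\le\dist(u,v,T)<2^{i+1}$. If $i<h$, then $c_i(u)=c_i(v)$, so $d<2^i$. If $i=h$, then $2^i\ge nW$. Hence $\dist(u,v,T)\ge\min\{d,nW\}$.

For the upper bound we may assume that $d$ is finite. Since $c_{i-1}(u)\ne c_{i-1}(v)$,
\[
\mathbb{E}[\dist(u,v,T)]\le\sum_{j=0}^{h-1}2^{j+2}\Pr[c_j(u)\ne c_j(v)].
\]
The scales with $2^j<16d$ contribute $O(d)$. By Lemma~\ref{lem:separate}, the other scales contribute at most
\[
O(d)\sum_{j=0}^{h-1}\ln\frac{|B(u,2^{j-1})|}{|B(u,2^{j-4})|}+2^{h+2-2\ell}\le O(d)\cdot3\ln n+1 .
\]
As $d\ge1$, the total is $O(d\log n)$.
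\QED

Lemma~\ref{lem:stretch} and Claims~\ref{clm:instances}, \ref{clm:changes} and \ref{clm:tree} prove Theorem~\ref{thm:main}.

\subsection{Sampling the Tree in Parallel}

\Proofof{Theorem~\ref{thm:parallel}}
Run the construction once, computing each set $\Near$ with Theorem~\ref{thm:sssp}(3). There are $O(\log^5 n)$ such computations, so even in sequence they take $\tO(m)$ work and polylogarithmic depth. Every node then finds its centers from its own memberships in these sets. Sorting the $nh$ prefixes of the center sequences gives $T$. Lemma~\ref{lem:stretch} applies unchanged.
\QED

\subsection{Mixing Insertions and Deletions}

We give the reduction of \cite{FGH21} in the form that we need.

\Proofof{Theorem~\ref{thm:full}}
We use induction on $k$. For $k=1$, rebuild the tree after every update. For $k\ge2$, work in phases of $K=\lceil m^{1-1/k}\rceil$ updates.

At the start of a phase, initialize the decremental algorithm on the current graph. It receives the deletions of these initial edges and maintains a tree $T_0$. Let $E^+$ be the set of edges inserted during the phase and still present. Call a node a \emph{terminal} once it has been an endpoint of an edge inserted in the phase. Let $P$ be the subtree of $T_0$ formed by the root and the paths from the terminals to the root, and let $H=P\cup E^+$.

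There are at most $2K$ terminals. By Claim~\ref{clm:tree}, the graph $H$ undergoes $\tO(K)$ changes in the phase. We reserve $\tO(K)$ isolated nodes in advance, and use a fresh one as the copy in $H$ of each node that enters $P$. Then $H$ is a fully dynamic graph on a fixed node set. Its weights are at most $nW=K^{O(1)}$. Maintain an embedding $T_1$ of $H$ by the algorithm for $k-1$, with fresh coins. The updates of $H$ are independent of these coins.

The output $T$ consists of $T_1$, the edges of $T_0$ outside $P$, and an edge of length zero from each node of $P$ to its copy in $T_1$. Removing the edges of $P$ from $T_0$ leaves exactly one node of $P$ in each component, so $T$ is a tree.

Let $G'=T_0\cup E^+$. The nodes of $P$ are connected in $H$, so their distances in $T_1$ are at least those in $H$. It follows that $\dist(u,v,T)\ge\dist(u,v,G')$ for $u,v\in V$. A path from $u$ to $v$ in $G'$ breaks into edges of $E^+$ and paths of $T_0$ between leaves. Each piece is at least as long as the distance between its ends in the metric $\min\{\dist(\cdot,\cdot),nW\}$. Hence $\dist(u,v,T)\ge\min\{\dist(u,v),nW\}$.

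Conversely, every edge of $G'$ belongs to $T$ or to $H$. Conditioned on the coins of $T_0$, the expectation of $\dist(u,v,T)$ is therefore $O(\log^{k-1}n)\dist(u,v,G')$. Every edge of $G$ belongs to $E^+$ or to the graph embedded by $T_0$. Summing along a shortest path gives $\mathbb{E}[\dist(u,v,G')]=O(\log n)\dist(u,v)$. So the stretch is $O(\log^kn)$.

A phase takes $m^{1+o(1)}+\tO(K)\cdot K^{1/(k-1)+o(1)}$ time, which is $m^{1/k+o(1)}$ per update.
\QED

\appendix

\section{Missing proofs}\label{sec:missing}

\Proofof{Lemma~\ref{lem:near}}
If $r<1$, take $\Near(S,r)=S$. Otherwise add a new source, joined to every node of $S$ by an edge of weight $1$. Since $S$ is monotone, the enlarged graph receives the same type of updates as $G$. Apply Theorem~\ref{thm:sssp} with $\eta=\eps/2$, and say that $v$ \emph{passes} if $\delta(v)\le(1+\eps/2)(1+r)$. Every node of $B(S,r)$ passes. Every node that passes satisfies
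\[
\dist(v,S)\le(1+\eps/2)(1+r)-1\le(1+\eps)r.
\]

In the decremental setting, let $\Near(S,r)$ consist of the nodes that have passed at all moments so far. Such a node passes now, which gives the second inclusion. As $\dist(v,S)$ never decreases, a node of $B(S,r)$ has always been in $B(S,r)$, which gives the first.

In the incremental setting, let $\Near(S,r)$ consist of the nodes that have passed at some moment. The first inclusion is immediate, and the second holds because $\dist(v,S)$ never increases.

In both settings the set is monotone, and a node has to be examined only when its estimate changes.
\QED

\Proofof{Lemma~\ref{lem:blur}}
Put $\sigma_i=\sigma/(4\ell^{i-1})$ for $i\ge1$. For $1\le i\le\ell$, draw $\rho_i$ once, independently and uniformly from $\{\eps\sigma_i,2\eps\sigma_i,\dots,\sigma_i\}$. Using Lemma~\ref{lem:near}, maintain the monotone sets
\[
Z_0=\Near(S,r),\qquad Z_i=\Near(Z_{i-1},\rho_i)\quad(1\le i\le\ell),
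\]
and output $Z_\ell$. These sets satisfy $Z_0\subseteq\dots\subseteq Z_\ell$. Also $Z_\ell\subseteq B(Z_i,\beta_i)$, where
\[
\beta_i=(1+\eps)\sum_{j>i}\sigma_j=\frac{1+\eps}{1-1/\ell}\,\sigma_{i+1}\le(1+2/\ell)\sigma_{i+1}.
\]
Since $\eps r\le\sigma/2$ and $\beta_0\le\sigma/2$, property (1) follows.

For (2), let $u\ne v$ and $d=\dist(u,v)\ge1$. We may assume $d\le\sigma_1$, as otherwise the bound exceeds $1$. Let $g$ be the last index with $\sigma_g\ge d$. Since $\sigma_{\ell+1}<1$, we have $g\le\ell$. Let $D_i=\min\{\dist(u,Z_i),\dist(v,Z_i)\}$. Let $E_i$ be the event that $D_i\le\beta_i$ and $Z_i$ does not contain both $u$ and $v$. If $Z_\ell$ separates the pair, then all of $E_1,\dots,E_g$ occur.

Condition on $\rho_1,\dots,\rho_{i-1}$. Lemma~\ref{lem:near} is deterministic, so this fixes $D_{i-1}$ and the outcomes of $E_1,\dots,E_{i-1}$. If $E_i$ occurs, then
\[
D_{i-1}\le D_i+(1+\eps)\rho_i\le\beta_i+\rho_i+\eps\sigma_i .
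\]
Moreover $\rho_i<D_{i-1}+d$, since otherwise both nodes lie in $Z_i$. Thus $\rho_i$ must fall in a fixed interval of length $d+\beta_i+\eps\sigma_i$. Using $\eps\sigma_i\le\sigma_{i+1}/\ell$, the conditional probability of $E_i$ is at most
\[
\frac{d+\beta_i+2\eps\sigma_i}{\sigma_i}\le\frac{d+(1+4/\ell)\sigma_{i+1}}{\sigma_i}.
\]
For $i<g$ this is at most $(\sigma_{i+1}/\sigma_i)\exp(4/\ell+d/\sigma_{i+1})$. For $i=g$ it is at most $3d/\sigma_g$, because $\sigma_{g+1}<d$. Finally $\sum_{i<g}d/\sigma_{i+1}\le2$, so the product of these bounds is at most
\[
\frac{\sigma_g}{\sigma_1}\cdot e^{6}\cdot\frac{3d}{\sigma_g}=\frac{12e^6d}{\sigma}.
\]
\QED

\Proofof{Lemma~\ref{lem:light}}
Let $\mu=\min\{\lambda_t,1/2\}$. Within a block $p_s$ is constant, so $\lambda_s$ does not increase. Let $t'$ be the smallest index that begins a block and has $\lambda_{t'}\ge\mu$. The first index of the block of $t$ qualifies, so $t'$ exists and $t'\le t$.

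If $t'=1$, then $\mu\le n2^{-2\ell}\le2^{-\ell}$. Hence $8\ell\mu<\ln2$, and the claimed bound exceeds $1$.

Otherwise, let $s$ be any index of the block that ends at $t'-1$. The minimality of $t'$ gives $\lambda_s<\mu\le1/2$. Also $p_s=p_{t'}/2$ and $O_{s+1}\supseteq O_{t'}$, so $p_s|O_{s+1}|\ge\mu/2$. Therefore
\[
\Pr[U_s]=|O_{s+1}|\,p_s(1-p_s)^{|O_s|-1}\ge\frac\mu2(1-\lambda_s)\ge\frac\mu4 .
\]
These $32\ell$ events are independent, so all of them fail with probability at most $e^{-8\ell\mu}$.
\QED

\Proofof{Claim~\ref{clm:changes}}
Fix a scale, a node $v$ and an index $t$. The sets $X_t$ and $\bigcup_a(Y_{t,a,0}\cap Y_{t,a,1})$ are monotone, so the membership of $v$ in each changes at most once. Hence $v$ switches between captured and not captured by $S_t$ at most twice.

The offered node is the same at all moments when $S_t$ captures $v$. Otherwise, for some $a$, the node $v$ would have to leave one of $Y_{t,a,0},Y_{t,a,1}$ and join the other, which monotonicity forbids. So $c(v)$ changes only at one of the at most $2L$ switches.

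After each update, we recompute the centers of every node whose membership in some $X_t$ or $Y_{t,a,b}$ has changed. This happens $\tO(1)$ times per node, and by Claim~\ref{clm:capture}(1) each recomputation takes $\tO(1)$ time.
\QED

\end{document}
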